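\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{A breakdown criterion for the Einstein vacuum equations\\ below Lipschitz regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a smooth solution of the Einstein vacuum equations can be continued for as long as the metric stays non-degenerate and its Christoffel symbols stay in $L^p$ of spacetime, for a finite exponent $p$ that depends only on the dimension. The criterion is local and holds in arbitrary coordinates. It involves no symmetry, no smallness and no bound on curvature. Earlier criteria at the level of first derivatives required a supremum in space. The proof uses an analogue, in all null directions at once, of the renormalization used for rough characteristic data by Luk and Rodnianski, by Luk and by Angelopoulos in two fixed null directions.
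\end{abstract}

\section{Introduction}

We study the formation of singularities in smooth solutions of the Einstein vacuum equations
\begin{equation}\label{einstein}
R_{\alpha\beta}(g)=0
\end{equation}
in spacetime dimension $d\ge 3$. A \textit{breakdown criterion} names a quantity that has to become infinite when a solution cannot be continued. For a quasilinear wave equation the energy method provides the quantity $\int\|\pa g(t)\|_{L^\infty}\,dt$. The supremum in space looks unavoidable, since it controls the rate at which a wave is blue-shifted along a light ray.

The purpose of this article is to show that for \eqref{einstein} it can be avoided: \textit{integrability} of a large finite power of the connection is enough. We have a global and a local result, whose informal versions are as follows.

\begin{theorem}
There is a finite $p_0=p_0(d)$ with the following property. Let $g$ be a smooth vacuum metric on $[0,T)\times\Sigma$, where $\Sigma$ is compact and the time slices are uniformly spacelike. If $g$ does not degenerate and
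$$\int_0^T\!\!\int_\Sigma|\pa g|^{p_0}\,dx\,dt<\infty,$$
then the solution continues past $t=T$ as a smooth vacuum spacetime.
\end{theorem}

No condition is placed on the foliation or on the coordinates beyond those stated. The first result follows from the second, which concerns a single point.

\begin{theorem}
Let $g$ be a smooth vacuum metric inside a sufficiently wide backward cone, with spacelike boundary. If $\pa g\in L^{p_0}$ in this cone and $g$ is non-degenerate at the vertex, then the vertex is a regular point of a smooth vacuum extension.
\end{theorem}

The precise statements are Theorems \ref{thm:global} and \ref{thm:local}. Our $p_0$ is large, and we do not determine the optimal exponent.

\subsection{Historical remarks}

Anderson \cite{And} proved that a vacuum spacetime foliated by hypersurfaces of constant mean curvature can be continued while its curvature is bounded. Klainerman and Rodnianski \cite{KR} lowered this by one derivative: it suffices that the second fundamental form and the gradient of the logarithm of the lapse are bounded. Wang \cite{Wang} weakened the hypothesis to a bound in $L^1_tL^\infty_x$. See also \cite{Par,Shao,VM}.

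A different line of work gives up pointwise bounds, but asks for at least two derivatives of the metric. It includes the local theory in $H^{2+}$ of \cite{KRrough,ST} and the bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel \cite{KRS}. To our knowledge it was open whether any bound of the form $\pa g\in L^p$, $p<\infty$, prevents breakdown. Such a bound does not control the curvature in any Lebesgue space. It also gives only a H\"older modulus of continuity, and for general linear wave operators energy estimates fail below the log-Lipschitz modulus \cite{CDS,CL}. The structure of \eqref{einstein} therefore has to be used in the energy estimate itself.

Several of our tools come from elsewhere. Normal forms go back to Shatah \cite{Sha}. The closest result in spirit is that of Ai, Ifrim and Tataru \cite{AIT}, who used normal forms to obtain energy estimates with non-Lipschitz coefficients for the timelike minimal surface equation. That an elliptic gauge reveals the null forms $Q_{\alpha\beta}$ is familiar from \cite{KM,KRS}, and our algebra is close to that of Lindblad and Rodnianski \cite{LinRod}. The splitting of a trilinear null form into nearly parallel and transversal interactions appears in Ionescu and Pausader \cite{IP}. Huneau and Luk \cite{HL} used this splitting, together with a trilinear identity for $Q_0$ equivalent to \eqref{renorm} below, for Lipschitz metrics oscillating at a single scale. The way in which we close the estimates resembles the rough Gronwall argument of \cite{DGHT}.

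\subsection{Ideas of the proof}

A related work is that of Angelopoulos \cite{Ang}, which builds on \cite{LR1,LR2,Luk}. There, spacetimes are constructed from weighted integrability of the connection coefficients, while some curvature components are not controlled at all. Two of its ideas have analogues in our proof.

i) A term that cannot be estimated is removed by a \textit{renormalization}. The curvature component $\rho$ is replaced by $\rho-\frac12\hat\chi\cdot\underline{\hat\chi}$, whose transport equation no longer contains $\underline{\hat\chi}\cdot\alpha$. The reason this works is that the interaction of two waves travelling in different null directions is a total derivative, up to better terms.

ii) The energy carries a weight that vanishes at the singular boundary, so that no uniform regularity is needed there.

In \cite{Ang} the metric is rough in two fixed null directions and regular in the angular ones. In our problem every null direction may be rough, at every frequency, and we cannot rely on a double null foliation. We therefore renormalize in frequency space. Transversal interactions are total derivatives, as in i). Nearly parallel interactions are small, because in a suitable gauge the equations contain only null forms.

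One new difficulty arises. The renormalization creates quartic terms which still contain the unbounded factor $\pa g$. We show that they are cubic terms of the original type with a small H\"older coefficient. Taking a supremum over all such coefficients then closes the argument.

\subsection{Outline of the paper}

Section \ref{gauge} introduces the gauge and section \ref{eq} the equations. The norms are defined in section \ref{norms} and the results are stated in section \ref{main}. Section \ref{basic} collects basic inequalities. Section \ref{p1} proves the main estimate, and section \ref{p2} deduces the two criteria. Section \ref{aside} discusses the hypotheses.

\section{Elliptic gauge and coordinate system}\label{gauge}

We write $x=(x^0,\bar x)\in\R^d$ and $\eta=\mathrm{diag}(-1,1,\dots,1)$. All indices run from $0$ to $d-1$, and repeated indices are summed whatever their position. The norm $|\cdot|$ and the Laplacian $\Delta$ are the Euclidean ones of $\R^d$. Throughout, $p>\max(d,4)$ and $\ep=d/p$. We use the truncated cones
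$$\cC_a^R=\{x:\ x^0<-a|\bar x|,\ |x|<R\},\qquad \cC=\cC^1_{1/16}.$$
A metric on $\cC$ with $\pa g\in L^p(\cC)$ extends continuously to $\overline\cC$, by Morrey's inequality. The operator
$$(\mathcal LY)_j=-\Delta Y_j-\pa_j\pa_iY_i$$
has symbol $|\xi|^2I+\xi\otimes\xi$, and so it is elliptic.

\begin{proposition}\label{prop:gauge}
Let $g$ be a smooth Lorentzian metric on $\cC$ with $\pa g\in L^p(\cC)$ and $g(0)=\eta$. For every small $\delta>0$ there are $r>0$, a $C^1$ diffeomorphism $\Phi$ of $\R^d$ with $\Phi(0)=0$ and $|D\Phi-I|\le\delta$, and a metric $\eta+h$ on $\R^d$, such that
\begin{equation}\label{small}
\|h\|_{L^\infty}+\|\pa h\|_{L^2}+\|\pa h\|_{L^p}\le\delta,\qquad \pa_ih_{ij}=0 .
\end{equation}
Moreover $h$ is smooth on $\cC^{40}_{1/8}$, and $y\mapsto r\Phi^{-1}(y)$ is a smooth isometric embedding of $(\cC^{40}_{1/8},\eta+h)$ into $(\cC,r^{-2}g)$.
\end{proposition}

\begin{proof}
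The norm of $g(r\,\cdot)-\eta$ in $W^{1,p}(\cC_{1/16}^{50})$ is $O(r^{1-\ep})$. Extend this tensor to $k\in W^{1,p}(\R^d)$, supported in a fixed ball, with norm $\delta_1=O(r^{1-\ep})$. We look for $\Phi=\mathrm{id}+\eta^{-1}Y$ and define $\eta+h=\Phi_*(\eta+k)$, that is,
$$(\eta+h)\circ\Phi=(D\Phi)^{-T}(\eta+k)(D\Phi)^{-1}.$$
By the chain rule,
$$(\pa_ih_{ij})\circ\Phi=\big(\mathcal LY+a(k,\pa Y)\pa^2Y+a'(\pa Y)\pa k\big)_j,$$
where $a$ and $a'$ are smooth and $a(0,0)=0$.

For $F\in L^2\cap L^p$ the equation $\mathcal LY=F$ has a solution, linear in $F$, with $Y(0)=0$ and
$$\|\pa Y\|_{L^\infty}+\|\pa^2Y\|_{L^2\cap L^p}\lesssim\|F\|_{L^2\cap L^p}.$$
Indeed, $\pa Y$ is the convolution of $F$ with a kernel of size $|x|^{1-d}$, where $2<d<p$, and the bound for $\pa^2Y$ is the Calder\'on--Zygmund inequality. Hence $Y\mapsto-\mathcal L^{-1}(a\,\pa^2Y+a'\,\pa k)$ is a contraction of a ball of radius $O(\delta_1)$ in this norm. For small $r$ its fixed point gives \eqref{small}.

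On $\cC^{50}_{1/16}$, where $k$ is smooth, $Y$ solves an elliptic system with H\"older coefficients, and it is smooth by Schauder theory. Finally $\Phi(\cC^{50}_{1/16})\supset\cC^{40}_{1/8}$, because $\Phi$ is $C^1$-close to the identity.
\end{proof}

From now until section \ref{p2}, $g=\eta+h$ is a metric on $\R^d$ that satisfies \eqref{small} and is smooth and vacuum on $\cC^{40}_{1/8}$.

\section{The equations}\label{eq}

For a symmetric 2-tensor $v$ and functions $\phi,\psi$ we set
$$m^{\alpha\beta}=|\det g|^{1/2}g^{\alpha\beta},\qquad \Box=m^{\alpha\beta}\pa_\alpha\pa_\beta,\qquad Z_j[v]=m^{\alpha\beta}\Big(\pa_\alpha v_{\beta j}-\tfrac12\pa_jv_{\alpha\beta}\Big),$$
$$Q_{\alpha\beta}(\phi,\psi)=\pa_\alpha\phi\,\pa_\beta\psi-\pa_\beta\phi\,\pa_\alpha\psi .$$
We regard $m=m(h)$ as a function of $h$, and $m'[v]$ is its derivative in the direction $v$. The letter $f$ in $f(h)$ stands for a smooth function. A \textit{quadratic term} is a finite sum of expressions $f(h)\pa h\,\pa h$.

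The coordinate formula for the Ricci tensor reads
\begin{equation}\label{eq:h}
\Box h_{ij}=\pa_iZ_j[h]+\pa_jZ_i[h]+\cN_{ij}(\pa h,\pa h)+S_{ij},\qquad S=-2|\det g|^{1/2}\mathrm{Ric}(g).
\end{equation}
Here $|\det g|^{-1/2}\cN_{ij}$ is a linear combination of monomials obtained from $\pa_\alpha h_{ab}\,\pa_\beta h_{ce}$ by two contractions with $g^{-1}$. The distribution $S$ vanishes on $\cC^{40}_{1/8}$, and
\begin{equation}\label{eq:S}
S=\pa S'+S'',\qquad |S'|\lesssim|\pa h|,\qquad |S''|\lesssim|\pa h|^2 .
\end{equation}

The gauge condition has two consequences. First, it gives $\pa_i(m^{\alpha\beta}\pa_\beta h_{ij})=\pa_im^{\alpha\beta}\pa_\beta h_{ij}$, as one sees by mollifying the factor $h_{ij}$. Applying $\pa_i$ to \eqref{eq:h} we obtain
\begin{equation}\label{eq:Z}
\mathcal LZ[h]=\pa F+\operatorname{div}S
\end{equation}
with a quadratic term $F$.

Second, let $\pi(\xi)=I-\xi\otimes\xi/|\xi|^2$, and let $\Pi$ be the Fourier multiplier that applies $\pi$ to both indices of a 2-tensor. Away from the frequency $\xi=0$, $\Pi$ fixes $h$ and annihilates $\pa_iZ_j+\pa_jZ_i$. So if $P$ is a scalar multiplier with symbol in $C_c^\infty(\R^d\setminus0)$ and $B=P\Pi$, then
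\begin{equation}\label{eq:hN}
\Box Ph=B\cN+BS-[B,m^{\alpha\beta}]\pa_\alpha\pa_\beta h .
\end{equation}

\paragraph{Null structure.} In this paragraph the coefficients $g$, $m$, $m'$ are frozen at a constant value. For a function or tensor $\phi$ whose spectrum avoids the origin put $\phi_{(\gamma)}=\Delta^{-1}\pa_\gamma\phi$, so that $\pa_\gamma\phi_{(\gamma)}=\phi$. We have $m'[\pa_\alpha v]^{\alpha\beta}=-g^{\beta j}Z_j[v]$, and direct computation gives
\begin{align}
m'[\pa_\gamma v]^{\alpha\beta}\pa_\alpha\psi&=m'[Q_{\gamma\alpha}(v,\psi)]^{\alpha\beta}-g^{\beta j}Z_j[v]\,\pa_\gamma\psi,\label{A1}\\
m^{\alpha\beta}\pa_\alpha\phi\,\pa_\beta\psi&=m^{\alpha\beta}Q_{\gamma\beta}(\pa_\alpha\phi_{(\gamma)},\psi)+\Box\phi_{(\gamma)}\,\pa_\gamma\psi,\label{A2}\\
\pi_{ij}(D)(\psi\,\pa_j\phi)&=\Delta^{-1}\pa_\alpha Q_{i\alpha}(\phi,\psi).\label{A3}
\end{align}

\begin{proposition}\label{prop:alg}
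For symmetric tensors $u,v$, the expression $\cN_{ij}(\pa u,\pa v)$ is a linear combination, with coefficients smooth in $g$, of terms of the following types:
\begin{itemize}
\item[a)] $Q_{\alpha\beta}$ applied to a component of $u$ and a component of $v$;
\item[b)] $Z[u]\,\pa v$ and $\pa u\,Z[v]$;
\item[c)] $m^{\alpha\beta}\pa_\alpha u\,\pa_\beta v$;
\item[d)] monomials in which one of the free indices $i,j$ is the index of a derivative.
\end{itemize}
\end{proposition}

\begin{proof}
Consider a monomial obtained from $\pa_\alpha u_{ab}\,\pa_\beta v_{ce}$. It is of type d) if $\alpha$ or $\beta$ is free, and of type c) if $\alpha$ is contracted with $\beta$. Otherwise $\alpha$ is contracted with an index of $u$ or of $v$. In the latter case we exchange the two derivatives, at the cost of terms of type a). Now one factor is a divergence,
$$g^{\alpha a}\pa_\alpha w_{ae}=|\det g|^{-1/2}Z_e[w]+\tfrac12\pa_e\operatorname{tr}w,\qquad w\in\{u,v\}.$$
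The first summand gives type b). In the monomial that contains $\pa\operatorname{tr}w$ there remains one contraction among four indices, two of which belong to derivatives. So it is of type c) or d).
\end{proof}

\paragraph{The renormalization.} Let $\bar m^{\alpha\beta}$ be any smooth symmetric matrix and $\bar\Box=\pa_\alpha\bar m^{\alpha\beta}\pa_\beta$. The polarized energy--momentum tensor
$$\Theta^\alpha_\gamma(V,W)=\bar m^{\alpha\beta}(\pa_\beta V\pa_\gamma W+\pa_\beta W\pa_\gamma V)-\delta^\alpha_\gamma\,\bar m^{ij}\pa_iV\pa_jW$$
has divergence
\begin{equation}\label{eq:R}
\pa_\alpha\Theta^\alpha_\gamma(V,W)=\cR_\gamma(V,W):=\bar\Box V\,\pa_\gamma W+\bar\Box W\,\pa_\gamma V-\pa_\gamma\bar m^{ij}\,\pa_iV\pa_jW .
\end{equation}
It follows that
\begin{equation}\label{renorm}
2\bar m^{\alpha\beta}\pa_\alpha U\pa_\beta V\,\pa_\gamma W=\pa_\alpha\big(U\Theta^\alpha_\gamma(V,W)+V\Theta^\alpha_\gamma(U,W)\big)-U\cR_\gamma(V,W)-V\cR_\gamma(U,W).
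\end{equation}
This identity is analogous to the renormalization in \cite{Ang}.

\section{Definition of norms}\label{norms}

The letters $\mu,\lambda,\lambda',N$ denote dyadic numbers $\ge1$. Let $h=\sum_\lambda h_\lambda$, $h_\lambda=P_\lambda h$, be a Littlewood--Paley decomposition in all $d$ variables. The spectrum of $h_1$ lies in $|\xi|\le2$, and for $\lambda\ge2$ that of $h_\lambda$ lies in $\lambda/2\le|\xi|\le2\lambda$. For real $\Lambda\ge 1$, $h_{\le\Lambda}$ and $h_{>\Lambda}$ are the corresponding partial sums. We use the same notation for a tensor and for its components, and we write $\tau_z\phi=\phi(\cdot-z)$ and $\jb z=1+|z|$.

A \textit{$\lambda$-multiplier} is a Fourier multiplier whose symbol is a function of $\xi/\lambda$ belonging to a bounded subset of $C_c^\infty(\R^d\setminus0)$. It is an average of translations $\int K_\lambda(z)\tau_z\,dz$, with $K_\lambda=\lambda^dK(\lambda\,\cdot)$ and $K$ in a bounded set of Schwartz functions. In particular, for $\lambda\ge2$ the functions $\lambda^{-1}\pa h_\lambda$ and $\lambda(h_\lambda)_{(\gamma)}$ are averages of translates of $h_\lambda$, and $\lambda h_\lambda$ is a sum of averages of translates of $\pa h_\lambda$.

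Fix $\ell=10d^2$, $b=\ell-2$ and $J=\ell+1$. For $0<s\le1$ define the weight
$$\rho(x)=\max\Big\{0,\ \min\big(-x^0-s-\tfrac14|\bar x|,\ x^0+4\big)\Big\}.$$
It is bounded and $2$-Lipschitz, and its support is a compact subset of $\cC^{40}_{1/8}$. We set
$$\|\phi\|_\lambda=\|(\rho+\lambda^{-1})^\ell\phi\|_{L^2(\R^d)},\qquad \cO=1+\sup_{\lambda\ge1}\lambda^b\|\pa h_\lambda\|_\lambda .$$

The second quantity that we control measures cubic terms. For $\mu,\lambda,\lambda'\ge2$, $z_1,z_2,z_3\in\R^d$ and $\varphi\in C^{1/2}(\R^d)$, and for any choice of indices and components, let
\begin{align}
T&=\int\rho^{2\ell+1}\varphi\;Q_{\alpha\beta}(\tau_{z_1}h_\mu,\tau_{z_2}h_\lambda)\,\pa_\gamma\tau_{z_3}h_{\lambda'}\,dx,\label{def:T}\\
Y&=\jb{\mu z_1}\jb{\lambda z_2}\jb{\lambda'z_3}\Big(\frac\lambda{\lambda'}+\frac{\lambda'}\lambda\Big)\Big(1+\frac\mu\lambda\Big).\nonumber
\end{align}
For a small $\kappa>0$ we define
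$$\cT=\sup\ \mu^\kappa\,Y^{-J}(\lambda\lambda')^b\,|T|,$$
where the supremum runs over all these choices with $\|\varphi\|_{C^{1/2}}\le1$. The norm of $C^{1/2}$ includes the supremum norm. The quantity $Y$ measures the distance from the model case of an untranslated interaction with $\mu\le\lambda=\lambda'$.

\paragraph{Constants.} The letter $C$, which appears in exponents, depends only on $d$. We choose small parameters in the order
$$1\gg\sigma\gg\kappa\gg\ep,$$
all depending only on $d$. This fixes $p=p_0=d/\ep$. The implicit constants in $\lesssim$ may depend on $d,\sigma,\kappa,\ep$, but not on $h$, $\delta$, $s$, frequencies or translations. The number $\delta$ is chosen last.

\section{The main theorems}\label{main}

The analytic core of the paper is the following estimate, which is uniform as the support of $\rho$ approaches the vertex.

\begin{theorem}\label{thm:est}
There are $p_0=p_0(d)<\infty$ and $\delta=\delta(d)>0$ with the following property. If $h$ satisfies \eqref{small} with $p=p_0$, and $\eta+h$ is smooth and vacuum on $\cC^{40}_{1/8}$, then $\sup_{0<s\le1}\cO<\infty$.
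\end{theorem}

The two criteria are stated in terms of maximal globally hyperbolic developments \cite{CBG}. We orient time by $x^0$, respectively by $t$.

\begin{theorem}\label{thm:local}
Let $p\ge p_0(d)$, and let $g$ be a smooth vacuum metric on $\cC$ with $\pa g\in L^p(\cC)$ and $g(0)=\eta$. Then there are a compact spacelike disc $D\subset\cC$, which can be taken arbitrarily close to $0$, and a future development $R\subset\cC$ of an open part of $D$, such that:

i) every future-directed causal curve in $\cC$ that converges to $0$ is eventually contained in $R$;

ii) the isometric image of $R$ in the maximal development of the interior of $D$ has compact closure.

In particular these curves acquire endpoints in a smooth vacuum extension of $R$, and all scalar curvature invariants are bounded on $R$.
\end{theorem}

\begin{theorem}\label{thm:global}
Let $p\ge p_0(d)$, let $\Sigma$ be a closed manifold of dimension $d-1$, and let $g$ be a smooth vacuum metric on $M=[0,T)\times\Sigma$, $T<\infty$. Measuring tensors and derivatives with a smooth Riemannian metric on $[0,T]\times\Sigma$, assume that for some $c>0$
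$$g^{-1}\in L^\infty(M),\qquad g^{-1}(dt,dt)\le-c,\qquad \pa g\in L^p(M).$$
Then every future-inextendible causal curve of $M$ has a future endpoint in the maximal development of the data on $\{0\}\times\Sigma$.
\end{theorem}

The proof of Theorem \ref{thm:est} consists of two inequalities. The weighted energy identity gives $\cO^2\lesssim A+\cT+\delta\cO^2$, where $A$ depends on $h$ in a fixed compact subset of the smooth region. The renormalization gives $\cT\lesssim\delta(\cO^2+\cT)$. The point of the second inequality is the factor $\mu^\kappa$ in the definition of $\cT$. H\"older's inequality alone would \textit{lose} the factor $\mu^\ep$, which reflects that $\pa g$ is unbounded.

\section{Basic inequalities}\label{basic}

By Bernstein's and Morrey's inequalities,
\begin{equation}\label{b1}
\begin{gathered}
\|\pa^jh_\lambda\|_{L^\infty}\lesssim\delta\lambda^{j-1+\ep},\qquad |h-\tau_zh|\lesssim\delta|z|^{1-\ep},\\
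\|h_{>\Lambda}\|_{L^\infty}\lesssim\delta\Lambda^{-1+\ep},\qquad \|\pa h_{\le\Lambda}\|_{L^\infty}\lesssim\delta\Lambda^\ep .
\end{gathered}
\end{equation}
In particular each $f(h)$ is bounded in $C^{1/2}$. Since $\rho+\lambda^{-1}\lesssim\jb{\lambda z}\,\tau_z(\rho+\lambda^{-1})$, Young's inequality gives, for every $\lambda$-multiplier $B$,
\begin{equation}\label{b2}
\|\tau_z\phi\|_\lambda\lesssim\jb{\lambda z}^\ell\|\phi\|_\lambda,\qquad \|B\phi\|_\lambda\lesssim\|\phi\|_\lambda,\qquad \|B(\phi\psi)\|_\lambda\lesssim\lambda^\ep\|\phi\|_{L^p}\|\psi\|_\lambda .
\end{equation}
From $\|\phi\|_N\lesssim\|\rho^\ell\phi\|_{L^2}+N^{-\ell}\|\phi\|_{L^2}$ we get
\begin{equation}\label{b3}
\|\pa h_{>\Lambda}\|_N+\Lambda\|h_{>\Lambda}\|_N\lesssim(\Lambda^{-b}+N^{-\ell})\,\cO .
\end{equation}
The same bound holds for a single piece $h_\lambda$, $\lambda\ge2$, with $\Lambda=\lambda$.

Given $\lambda$, let $h^\flat=h_{\le\lambda^{1-\ep}}$. If $G$ is one of the expressions $f(h^\flat)\pa h^\flat$, $f(h^\flat)\pa h^\flat\pa h^\flat$, $f(h^\flat)\pa^2h^\flat$, then $\|\pa^kG\|_{L^2}\lesssim_k\delta\lambda^{(1-\ep)(k+1)}$. Taking $k$ large we find, for every $\lambda$-multiplier $B$,
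\begin{equation}\label{b4}
\|BG\|_\lambda\lesssim\delta\lambda^{-\ell}.
\end{equation}

The next two propositions are crude, in that they lose a factor $\lambda^{C\ep}$. We write $\phi=O_\lambda(a)$ for the pair of bounds
$$\|(\rho+\lambda^{-1})\phi\|_{L^\infty}\lesssim\delta a\lambda^{C\ep},\qquad \|\phi\|_\lambda\lesssim\delta a\lambda^{C\ep-b}\cO .$$

\begin{proposition}\label{prop:crude}
Let $B$ be a $\lambda$-multiplier and $F$ a quadratic term. Then
$$BF=O_\lambda(1),\qquad BS=O_\lambda(1),\qquad [B,f(h)]\pa h=O_\lambda(\lambda^{-1}),\qquad [B,m]\pa^2h=O_\lambda(1).$$
Moreover $\|BS\|_\lambda\lesssim\delta\lambda^{1-\ell}$.
\end{proposition}

\begin{proof}
For bounded $\lambda$ all the claims follow from \eqref{small}, so let $\lambda$ be large.

Since $\|F\|_{L^{p/2}}\lesssim\delta$, we have $\|BF\|_{L^\infty}\lesssim\delta\lambda^{2\ep}$. For the weighted bound we use
$$|F(h)-F(h^\flat)|\lesssim|\pa(h-h^\flat)|\,(|\pa h|+|\pa h^\flat|)+|h-h^\flat|\,|\pa h^\flat|^2$$
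together with \eqref{b1}--\eqref{b4}.

The distribution $S$ vanishes on the ball of radius $\rho(x)/2$ around $x$. When $\lambda\rho(x)\ge1$ we can therefore cut off the kernel of $B$ to $|z|\gtrsim\rho(x)$. By \eqref{eq:S} this gives, in all cases,
$$|BS|\lesssim(1+\lambda\rho)^{-\ell}\,\big(\lambda^d\jb{\lambda\,\cdot}^{-d-1}\big)*\big(\lambda|S'|+|S''|\big).$$
Both claims about $BS$ follow.

Next, $[B,f(h)]\pa h=\int K_\lambda(z)(\tau_zf(h)-f(h))\,\tau_z\pa h\,dz$ is bounded pointwise by a multiple of $\delta\lambda^{-1+2\ep}$. As $B\pa h^\flat=0$, it also equals
$$[B,f(h)]\pa(h-h^\flat)+B\big((f(h)-f(h^\flat))\pa h^\flat\big)+B\big(f(h^\flat)\pa h^\flat\big).$$
By \eqref{b1}--\eqref{b4}, each term has $\|\cdot\|_\lambda$ norm $\lesssim\delta\lambda^{-1+C\ep-b}\cO$.

Finally $[B,m^{\alpha\beta}]\pa_\alpha\pa_\beta h=[B\pa_\alpha,m^{\alpha\beta}]\pa_\beta h-B(\pa_\alpha m^{\alpha\beta}\pa_\beta h)$, and $\lambda^{-1}B\pa_\alpha$ is a $\lambda$-multiplier.
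\end{proof}

\begin{proposition}\label{prop:wave}
For $\lambda\ge2$ and $z\in\R^d$,
$$\Box\tau_zh_\lambda=O_\lambda\big(\jb{\lambda z}^C\big),\qquad Z[\tau_zh_\lambda]=O_\lambda\big(\lambda^{-1}\jb{\lambda z}^C\big).$$
\end{proposition}

\begin{proof}
For $z=0$ the first claim follows from \eqref{eq:hN} and Proposition \ref{prop:crude}. By \eqref{eq:Z}, $P_\lambda Z[h]=\lambda^{-1}(BF+B'S)$ with $\lambda$-multipliers $B,B'$. Also $Z[h_\lambda]-P_\lambda Z[h]$ is a sum of commutators $[P_\lambda,f(h)]\pa h$. This gives the second claim for $z=0$. For general $z$ we use \eqref{b2} and $|m-\tau_zm|\lesssim\delta\jb{\lambda z}\lambda^{-1+\ep}$.
\end{proof}

\section{Proof of Theorem \ref{thm:est}}\label{p1}

\textbf{Finiteness of the norms:} For fixed $s$ the tensor $h$ is smooth near the support of $\rho$. Hence $\|\pa h_\lambda\|_\lambda\le c_s\lambda^{-\ell}$, with $c_s$ depending on $h$ and $s$, and so $\cO<\infty$. By \eqref{b1} and \eqref{b2},
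\begin{equation}\label{trivial}
|T|\lesssim\delta\mu^\ep Y^\ell\,\|\pa h_\lambda\|_\lambda\|\pa h_{\lambda'}\|_{\lambda'}.
\end{equation}
Since $\mu\le Y\lambda$, $J=\ell+1$ and $b=\ell-2$, we also have $\cT<\infty$.

\medskip
\textbf{The equation for $h_N$:} We first show that, up to an error with no loss, $\Box h_N$ consists of null forms. Fix $N\ge2$ and put $\Lambda=N^{1+2\ell\ep}$. We consider pairs $(\mu,\lambda)$ of two kinds:
$$\text{(I)}\quad 2\le\mu\le N^{1/2},\ \ N/8\le\lambda\le8N;\qquad\quad\text{(II)}\quad N^{1/2}<\mu\le\Lambda,\ \ N^{1-\ep}<\lambda\le\Lambda .$$

\begin{proposition}\label{prop:structure}
Each component of $\Box h_N$ is the sum of an error $E$ with
\begin{equation}\label{err}
\|(\rho+N^{-1})E\|_N\lesssim\delta N^{-b}\cO
\end{equation}
and, for each pair $(\mu,\lambda)$ of kind (I) or (II), of a bounded number of terms
\begin{equation}\label{nullterm}
f(h)\int Q_{\alpha\beta}(\tau_{z_1}h_\mu,\tau_{z_2}h_\lambda)\,dw(z_1,z_2).
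\end{equation}
The signed measures $w$ satisfy $\int\jb{\mu z_1}^J\jb{\lambda z_2}^J\,d|w|\lesssim1$ in case (I), and $\lesssim N^{C\ep}$ in case (II).
\end{proposition}

\begin{proof}
For bounded $N$ we take $E=\Box h_N$, so let $N$ be large. We write $\equiv$ for equality up to terms that satisfy \eqref{err}. Let $B=P_N\Pi$, with kernel $K_N$, and let
$$h^\flat=h_{\le N^{1-\ep}},\qquad u=h_{\le\Lambda},\qquad h^\sharp=u-h^\flat .$$
By \eqref{b3},
\begin{equation}\label{sharp}
\|\pa^jh^\sharp\|_N\lesssim N^{j-1-b+\ell\ep}\cO\quad(j=0,1,2),\qquad \|\pa h_{>\Lambda}\|_N+\Lambda\|h_{>\Lambda}\|_N\lesssim N^{-b-\ep}\cO .
\end{equation}
We examine the right-hand side of \eqref{eq:hN}. Proposition \ref{prop:crude} gives $BS\equiv0$. In what follows, to \textit{freeze} a coefficient is to replace its value at the point of integration by $f(h(x))$, where $x$ is the point of evaluation. In each use below this gains a factor $N^{-1+C\ep}$ by \eqref{b1}, so by \eqref{sharp} the error is $\equiv0$.

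\textit{Step 1: reduction to bilinear terms.} In $B(f(h)\pa h\,\pa h)$ we can replace $\pa h$ by $\pa u$, by \eqref{b2} and \eqref{sharp}. We have $B(f(h)\pa h^\flat\pa h^\flat)\equiv0$, by \eqref{b4} and because $|f(h)-f(h^\flat)|\lesssim|h^\sharp|+|h_{>\Lambda}|$. Every remaining product contains a factor $\pa h^\sharp$, and we freeze its coefficient. Thus $B\cN$ reduces to a sum of the frozen terms
\begin{equation}\label{t1}
B\,\cN(\pa h_\mu,\pa h_\lambda),\qquad B\,\cN(\pa h_\lambda,\pa h_\mu),\qquad\text{with }\mu\le\Lambda,\ \ N^{1-\ep}<\lambda\le\Lambda .
\end{equation}

In $[B,m]\pa^2h$ we split $h=h_{>\Lambda}+h^\flat+h^\sharp$, and note that $Bh_{>\Lambda}=Bh^\flat=0$. The first part is
$$B\pa_\alpha(m^{\alpha\beta}\pa_\beta h_{>\Lambda})-B(\pa_\alpha m^{\alpha\beta}\pa_\beta h_{>\Lambda}).$$
Only frequencies of $m$ above $\Lambda/8$ contribute to the first term, and that part of $m$ has size $\lesssim\delta\Lambda^{-1+\ep}$. So both terms are $\equiv0$, by \eqref{b2} and \eqref{sharp}.

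For the second part we use \eqref{b4} and
$$m(h)-m(h^\flat)=m'[h^\sharp]+O\big(|h_{>\Lambda}|+|h-h^\flat|^2\big).$$
After freezing, it reduces to a sum of the terms
\begin{equation}\label{t2}
B\big(m'[h_\lambda]^{\alpha\beta}\pa_\alpha\pa_\beta h_\mu\big),\qquad \mu\le N^{1-\ep}<\lambda\le\Lambda .
\end{equation}
Those with $\mu\le N^{1/2}$ gain a factor $N^{-1/2+C\ep}$, and their sum is $\equiv0$.

In the third part we can replace $m(h)$ by $m(u)$, because $\Lambda^{-1+\ep}N^{1+\ell\ep}\le1$. We then write $\tau_zm(u)-m(u)=-\int_0^1z^\gamma\tau_{tz}\pa_\gamma m(u)\,dt$ and freeze $m'$. This leaves the terms
\begin{equation}\label{t3}
\int_0^1\!\!\int K_N(z)\,z^\gamma\,m'[\pa_\gamma\tau_{tz}h_\mu]^{\alpha\beta}\,\pa_\alpha\pa_\beta\tau_zh_\lambda\,dz\,dt,\qquad \mu\le\Lambda,\ \ N^{1-\ep}<\lambda\le\Lambda .
\end{equation}

If $\mu\le N^{1/2}$ and $\lambda\notin[N/8,8N]$, then \eqref{t1} and \eqref{t3} vanish. Indeed their symbols contain the symbol of $B$, or its gradient, evaluated at $t\xi+\xi'$ with $0\le t\le 1$, $|\xi|\le2\mu$ and $\lambda/2\le|\xi'|\le2\lambda$. The remaining terms with $\mu=1$ are $\equiv0$, since $\|\pa h_1\|_{L^\infty}\lesssim\delta$. Only pairs of kinds (I) and (II) are left.

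\textit{Step 2: null structure.} The coefficients are now frozen, so the identities of section \ref{eq} apply.
\begin{itemize}
\item In \eqref{t3} we use \eqref{A1} with $v=\tau_{tz}h_\mu$ and $\psi=\pa_\beta\tau_zh_\lambda$.
\item In \eqref{t2} we write $h_\lambda=\pa_\gamma(h_\lambda)_{(\gamma)}$, and use \eqref{A1} with $v=(h_\lambda)_{(\gamma)}$ and $\psi=\pa_\beta h_\mu$.
\item In \eqref{t1} we use Proposition \ref{prop:alg}. To type c) we apply \eqref{A2} with $\phi=h_\mu$. To type d) we apply \eqref{A3}, using the factor $\pi$ of $B$ that acts on the index of the derivative.
\end{itemize}
We then express all multipliers as averages of translations. The terms that contain a form $Q$ become \eqref{nullterm}. They carry one of the factors $1$, $\lambda/N$, $\mu/N$, $\mu/\lambda$, and the translations have one of the scales $\mu^{-1}$, $\lambda^{-1}$, $N^{-1}$. Translations of scale $\mu^{-1}$ act only on $h_\mu$. This gives the bounds for $w$.

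The other terms are averages, with the same bounds, of products
$$Z[\tau_{z_1}h_\mu]\,\pa\tau_{z_2}h_\lambda,\qquad \mu^{-1}\Box\tau_{z_1}h_\mu\;\pa\tau_{z_2}h_\lambda,\qquad \pa\tau_{z_1}h_\mu\;Z[\tau_{z_2}h_\lambda].$$
Here $Z$ and $\Box$ have their coefficients at the point of evaluation, so Proposition \ref{prop:wave} applies. We use its pointwise bound for the first two products and its weighted $L^2$ bound for the third. The left-hand side of \eqref{err} is then $\lesssim\delta\mu^{-1+C\ep}N^{-b}\cO$ in case (I), and $\lesssim\delta N^{-1/2+C\ep}N^{-b}\cO$ in case (II). These bounds can be summed over all pairs.
\end{proof}

\textbf{Almost conservation of energy and momentum:} Let $V=\tau_{z_2}h_\lambda$ and $W=\tau_{z_3}h_{\lambda'}$ with $\lambda,\lambda'\ge2$. From now on $\bar\Box$, $\Theta$ and $\cR$ are defined with
$$\bar m=m(h_{\le\bar\Lambda}),\qquad \bar\Lambda=\max(\lambda,\lambda')^{1+2\ep}.$$
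By \eqref{b1},
\begin{equation}\label{mbar1}
|\bar m-m|\lesssim\frac{\delta}{\max(\lambda,\lambda')},\qquad |\pa\bar m|\lesssim\delta\bar\Lambda^\ep,\qquad \pa_\gamma\bar m=\sum_{2\le\mu\le\bar\Lambda}m'[\pa_\gamma h_\mu]+O(\delta).
\end{equation}
Since $m'[\pa_\alpha h_\mu]^{\alpha\beta}=-g^{\beta j}Z_j[h_\mu]$, Proposition \ref{prop:wave} and \eqref{A1} give, for any function $\psi$,
\begin{equation}\label{mbar2}
\rho\,|\pa_\alpha\bar m^{\alpha\beta}|\lesssim\delta,\qquad \pa_\gamma\bar m^{\alpha\beta}\pa_\alpha\psi=\sum_{2\le\mu\le\bar\Lambda}m'[Q_{\gamma\alpha}(h_\mu,\psi)]^{\alpha\beta}+e\,\pa\psi,
\end{equation}
where $\rho|e|\lesssim\delta$ and $|e|\lesssim\delta\bar\Lambda^\ep$.

\begin{proposition}\label{prop:cons}
With $Y_0=\jb{\lambda z_2}\jb{\lambda'z_3}(\lambda/\lambda'+\lambda'/\lambda)$, we have for all $\varphi\in C^{1/2}$ that
$$\Big|\int\rho^{2\ell+1}\varphi\,\cR_\gamma(V,W)\,dx\Big|\lesssim Y_0^C\,\|\varphi\|_{C^{1/2}}\,(\lambda\lambda')^{-b}\,(\cT+\delta\cO^2).$$
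\end{proposition}

\begin{proof}
Let $\|\varphi\|_{C^{1/2}}=1$. For the last term of \eqref{eq:R} we use \eqref{mbar2} with $\psi=V$. The term $e$ contributes $\lesssim\delta\|\pa V\|_\lambda\|\pa W\|_{\lambda'}$. The null forms give integrals \eqref{def:T}, whose sum is
$$\lesssim Y_0^J(\lambda\lambda')^{-b}\,\cT\sum_{\mu\le\bar\Lambda}\mu^{-\kappa}(1+\mu/\lambda)^J\lesssim Y_0^C(\lambda\lambda')^{-b}\,\cT,$$
because $\bar\Lambda/\lambda\le Y_0^2\lambda^{2\ep}$ and $\ep\ll\kappa$.

The first two terms of \eqref{eq:R} are symmetric, so we consider $\bar\Box V\,\pa_\gamma W$. We write
$$\bar\Box V=\tau_{z_2}\Box h_\lambda+(\bar m-\tau_{z_2}\bar m)\pa^2V+\tau_{z_2}(\bar m-m)\,\pa^2V+\pa_\alpha\bar m^{\alpha\beta}\pa_\beta V .$$
By \eqref{mbar1} and \eqref{mbar2}, the last two terms contribute $\lesssim\delta Y_0^C(\lambda\lambda')^{-b}\cO^2$.

The second term equals $\int_0^1z_2^\gamma\,(\tau_{tz_2}\pa_\gamma\bar m^{\alpha\beta})\,\pa_\alpha\pa_\beta V\,dt$. We treat it with the translate of \eqref{mbar2}, exactly as above. Here $z_2^\gamma\pa_\beta V$ is $\lambda|z_2|$ times an average of translates of $V$, and $\rho|\tau_{tz_2}e|\lesssim\delta(1+|z_2|\bar\Lambda^\ep)\lesssim\delta Y_0^C$.

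To the first term we apply Proposition \ref{prop:structure} with $N=\lambda$. The error $E$ contributes $\lesssim\delta Y_0^C(\lambda\lambda')^{-b}\cO^2$. The terms \eqref{nullterm} give averages of integrals \eqref{def:T}, with coefficient $\varphi\,\tau_{z_2}f(h)$. Their sum is
$$\lesssim Y_0^C(\lambda\lambda')^{-b}\,\cT\Big(\sum_{\rm(I)}\mu^{-\kappa}+\sum_{\rm(II)}\mu^{-\kappa}\lambda^{C\ep}\Big).$$
The bracket is $\lesssim1$, since $\mu>\lambda^{1/2}$ in case (II) and $\ep\ll\kappa$.
\end{proof}

We now estimate $T$ itself. Put $U=\tau_{z_1}h_\mu$, keep $V$ and $W$ as above, and let $\|\varphi\|_{C^{1/2}}\le1$. Note that $\lambda,\lambda'\ge\mu/Y$. Let $\theta=\mu^{-\sigma}/100$. Take a smooth even partition of unity $\{\chi_k\}$ on the unit sphere at scale $\theta$, with bounded overlap and with $\chi_k$ supported within $\theta$ of $\pm\omega_k$. We regard the $\chi_k$ as multipliers of order zero. We write $k\sim k'$ if $\omega_k$ is within $3\theta$ of $\pm\omega_{k'}$, and we split
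$$Q_{\alpha\beta}(U,V)=Q^{\parallel}+Q^{\pitchfork},\qquad Q^\parallel=\sum_{k\sim k'}Q_{\alpha\beta}(\chi_kU,\chi_{k'}V).$$
Accordingly $T=T^\parallel+T^\pitchfork$.

\medskip
\textbf{Cubic terms, 1. Nearly parallel interactions:} Let $k\sim k'$, and use Euclidean coordinates whose first axis is $\omega_k$. Each product in $Q_{\alpha\beta}$ then contains a derivative orthogonal to $\omega_k$, which gains a factor $\theta$. Multipliers adapted to a box of size $\mu\times(\theta\mu)^{d-1}$ have kernels that are uniformly bounded in $L^1$. Hence $Q^\parallel$ is a bounded number of sums of the form
$$\theta\sum_{k\sim k'}A_{kk'}\,B_{kk'}(\pa V),\qquad \|A_{kk'}\|_{L^\infty}\lesssim\delta\mu^\ep .$$
Here $A_{kk'}$ has spectrum in $|\xi|\sim\mu$, within an angle $O(\theta)$ of $\pm\omega_k$. The multiplier $B_{kk'}$ has a bounded symbol, adapted to the same sector in $|\xi|\sim\lambda$.

Let $\widetilde P$ be a $\lambda'$-multiplier with real even symbol and $\widetilde PW=W$. For $\phi\in L^2$, the spectrum of $\widetilde P(A_{kk'}B_{kk'}\phi)$ lies within an angle $O(Y^2\theta)$ of $\pm\omega_k$. These sectors overlap $O(Y^C)$ times. By Plancherel's theorem,
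\begin{equation}\label{orth}
\Big\|\widetilde P\sum_{k\sim k'}A_{kk'}B_{kk'}\phi\Big\|_{L^2}\lesssim\delta\mu^\ep Y^C\|\phi\|_{L^2}.
\end{equation}

It remains to insert the weight. Let $\varrho=\rho^{\ell+1/2}$, so that $\rho^{2\ell+1}\varphi=\varrho\cdot\varrho\varphi$. For $a=\varrho$ and for $a=\varrho\varphi$ we have $|a-\tau_za|\lesssim|z|^{1/2}(\tau_z\rho+|z|)^\ell$. Therefore
$$\|[B_{kk'},\varrho]\pa V\|_{L^2}\lesssim\theta^{-C}\lambda^{-1/2}\|\pa V\|_\lambda,\qquad \|(1-\widetilde P)(\varrho\varphi\,\pa W)\|_{L^2}\lesssim\lambda'^{-1/2}\|\pa W\|_{\lambda'} .$$
There are $O(\theta^{-C})$ pairs $k\sim k'$. Using \eqref{orth} with $\phi=\varrho\,\pa V$ for the main term, we conclude that
\begin{equation}\label{par}
|T^\parallel|\lesssim\delta Y^C\mu^\ep\big(\theta+\theta^{-C}\mu^{-1/2}\big)(\lambda\lambda')^{-b}\cO^2 .
\end{equation}

\textbf{Cubic terms, 2. Transversal interactions:} Let $\mu\xi$ and $\lambda\zeta$ be the frequencies of $U$ and $V$. The symbol of $Q^\pitchfork$ is $\mu\lambda\,q(\xi,\zeta)$. After inserting cutoffs, $q$ is supported where $|\xi|\sim|\zeta|\sim1$ and the lines of $\xi$ and $\zeta$ make an angle $\gtrsim\theta$. Its derivatives of order $n$ are $O(\theta^{-n})$.

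A Lorentzian form does not vanish identically on any 2-plane, so the restriction of $m$ to a 2-plane has norm $\gtrsim1$. On the support of $q$, an orthonormal basis of the plane of $\xi$ and $\zeta$ is obtained from $\xi,\zeta$ with coefficients $O(\theta^{-1})$. Hence
$$m(\xi,\xi)^2+m(\xi,\zeta)^2+m(\zeta,\zeta)^2\gtrsim\theta^4$$
there. Dividing by this sum we get
$$q=q_1\,m(\xi,\xi)+q_2\,m(\xi,\zeta)+q_3\,m(\zeta,\zeta),$$
where the $q_i$ are smooth in $(h,\xi,\zeta)$, with derivatives of order $n$ bounded by $\theta^{-C(n+1)}$. Fourier inversion in $(\xi,\zeta)$ now yields
$$Q^\pitchfork=\iint\Big(c_1\,\frac\lambda\mu\,\Box U'\,V'+c_2\,m^{\alpha\beta}\pa_\alpha U'\pa_\beta V'+c_3\,\frac\mu\lambda\,U'\,\Box V'\Big)\,da\,da',$$
where $U'=\tau_{a/\mu}U$ and $V'=\tau_{a'/\lambda}V$. For any exponent $C'$ depending only on $d$, the coefficients $c_i(x;a,a')$ satisfy
$$\iint\|c_i\|_{C^{1/2}_x}\big(\jb a\jb{a'}\big)^{C'}\,da\,da'\lesssim\theta^{-C}.$$

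It is enough to estimate the contributions of the three terms for fixed $a,a'$, with a coefficient $\varphi'$ of norm at most one in $C^{1/2}$ in place of $\varphi c_i$. To shorten the formulas we omit the common factor $(Y\jb a\jb{a'})^C(\lambda\lambda')^{-b}$.

By Proposition \ref{prop:wave}, the first term contributes $\lesssim\delta\mu^{-1+C\ep}\cO^2$. Here the spare power of $\rho$ in $\rho^{2\ell+1}$ multiplies $\Box U'$. The third term contributes $\lesssim\delta\mu^\ep\lambda^{-1+C\ep}\cO^2\lesssim\delta\mu^{-1+C\ep}\cO^2$.

In the second term we replace $m$ by $\bar m$, and $\varphi'$ by its mollification $\widetilde\varphi$ at scale $\mu^{-1/2}$. These changes cost $\lesssim\delta\mu^{-1/4+\ep}\cO^2$. The function $\Psi=\rho^{2\ell+1}\widetilde\varphi$ satisfies $|\pa\Psi|\lesssim\mu^{1/4}\rho^{2\ell}$. By the renormalization \eqref{renorm},
\begin{align*}
2\int\Psi\,\bar m^{\alpha\beta}\pa_\alpha U'\pa_\beta V'\,\pa_\gamma W={}&-\int\pa_\alpha\Psi\,\big(U'\Theta^\alpha_\gamma(V',W)+V'\Theta^\alpha_\gamma(U',W)\big)\\
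&-\int\Psi\,V'\,\cR_\gamma(U',W)-\int\rho^{2\ell+1}(\widetilde\varphi\,U')\,\cR_\gamma(V',W).
\end{align*}
An undifferentiated factor $U'$ or $V'$ gains $\mu^{-1}$ or $\lambda^{-1}$. So the first integral on the right is $\lesssim\delta\mu^{-3/4+\ep}\cO^2$.

For the second integral, Proposition \ref{prop:wave}, \eqref{mbar1} and \eqref{mbar2} give
$$\rho|\bar\Box U'|\lesssim\delta\mu^{C\ep},\qquad \|\rho^{\ell+1}\bar\Box W\|_{L^2}\lesssim\delta\lambda'^{C\ep-b}\cO,\qquad |\pa\bar m|\lesssim\delta\bar\Lambda^\ep,$$
up to powers of $Y\jb a\jb{a'}$. Thanks to the factor $V'$, this integral is $\lesssim\delta\lambda^{-1+C\ep}\cO^2\lesssim\delta\mu^{-1+C\ep}\cO^2$.

The last integral is the quartic term mentioned in the introduction. A direct estimate would lose $\lambda^{C\ep}$, which $\mu^{-1}$ cannot compensate when $\mu\ll\lambda$. However $\|\widetilde\varphi\,U'\|_{C^{1/2}}\lesssim\delta\mu^{-1/2+\ep}$, so Proposition \ref{prop:cons} bounds this integral by a multiple of $\delta\mu^{-1/2+\ep}(\cT+\delta\cO^2)$. Integrating in $a,a'$ we arrive at
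\begin{equation}\label{trans}
|T^\pitchfork|\lesssim\delta Y^C\theta^{-C}\mu^{-1/4+C\ep}(\lambda\lambda')^{-b}(\cO^2+\cT).
\end{equation}

\textbf{Closing the estimates:} If $Y\ge\mu^{2\kappa}$, then \eqref{trivial} gives $\mu^\kappa Y^{-J}(\lambda\lambda')^b|T|\lesssim\delta\cO^2$. If $Y\le\mu^{2\kappa}$, then \eqref{par} and \eqref{trans} give
$$\mu^\kappa(\lambda\lambda')^b|T|\lesssim\delta\,\mu^{C\kappa}\big(\mu^{-\sigma}+\mu^{C\sigma-1/4}\big)(\cO^2+\cT).$$
The powers of $\mu$ are bounded, by the choice of $\sigma$ and $\kappa$. Thus $\cT\lesssim\delta(\cO^2+\cT)$. As $\cT$ is finite, for small $\delta$ we obtain
\begin{equation}\label{Tfinal}
\cT\lesssim\delta\cO^2 .
\end{equation}

Now let $V$ be a component of $h_N$, $N\ge2$. Multiplying \eqref{eq:R} by $\rho^{2\ell+1}$ and integrating,
$$(2\ell+1)\int\rho^{2\ell}\,\pa_\alpha\rho\;\Theta^\alpha_0(V,V)=-\int\rho^{2\ell+1}\cR_0(V,V).$$
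For $\bar m=\eta$ we would have $\Theta^0_0=-|\pa V|^2$, while the spatial part of $\Theta_0$ has length at most $|\pa V|^2$. Since $|\bar m-\eta|\lesssim\delta$, it follows that
$$\pa_\alpha\rho\;\Theta^\alpha_0(V,V)\ge\tfrac12|\pa V|^2\qquad\text{where }\rho=-x^0-s-\tfrac14|\bar x|>0 .$$
The rest of the set $\{\rho>0\}$ lies in $K_0=\{-4\le x^0\le-2,\ |\bar x|\le4|x^0|\}$. This is a compact subset of $\cC^{40}_{1/8}$ that does not depend on $s$. As $h$ is smooth near $K_0$, we have $\|\pa h_N\|^2_{L^2(K_0)}\le AN^{-2b}$, with $A$ independent of $s$ and $N$.

By Proposition \ref{prop:cons} and \eqref{Tfinal},
$$\|\pa h_N\|_N^2\lesssim\int\rho^{2\ell}|\pa h_N|^2+N^{-2\ell}\lesssim(1+A+\delta\cO^2)N^{-2b}.$$
Hence $\cO^2\lesssim1+A+\delta\cO^2$. Since $\cO$ is finite and $\delta$ is small, $\cO^2\lesssim1+A$ uniformly in $s$. This proves Theorem \ref{thm:est}. \qed

\section{Proof of Theorems \ref{thm:local} and \ref{thm:global}}\label{p2}

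All the domains are bounded, so we may assume that $p=p_0$. We use three standard facts about the Cauchy problem \cite{CBG,HE,Rin}.
\begin{itemize}
\item[(F1)] Every development of a vacuum data set, or of an open subset of it, embeds isometrically into the maximal development of the whole data set, by a map that is the identity on the data. A maximal development is also the maximal development of each of its spacelike Cauchy hypersurfaces.
\item[(F2)] (Cauchy stability.) Consider vacuum data on $\{|\bar z|<3\}$ that are sufficiently close in $C^{d+2}\times C^{d+1}$ to the data induced by a constant metric within $\delta$ of $\eta$. Then the future half of their maximal development contains a coordinate region $M_0=\{z^0\ge0,\ |\bar z|+\frac{11}{10}z^0<\frac52\}$, based on the initial slice, on which the metric is within $2\delta$ of $\eta$.
\item[(F3)] In a globally hyperbolic spacetime, a compact spacelike acausal hypersurface with boundary is contained in a spacelike Cauchy hypersurface \cite{BS}.
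\end{itemize}

\paragraph{Proof of Theorem \ref{thm:local}:} We apply Proposition \ref{prop:gauge} and work in the coordinates $y$. Multiplying the metric by a constant does not affect the statement. For small $\tau>0$ let
$$D=\{y^0=-\tau,\ |\bar y|\le3\tau\},\qquad R=\{y^0\ge-\tau,\ |\bar y|<-\tfrac{11}{10}y^0\}.$$
The metric is close to $\eta$. So $R$ is a future development of its base, and i) holds.

Take $s=\tau/8$, so that $\rho\ge\tau/8$ on $D$. For $1\le k\le d+2$, by \eqref{b1}, Theorem \ref{thm:est} and the Cauchy--Schwarz inequality applied to a reproducing kernel of $h_N$, we have on $D$ that
$$|\pa^kh_N|\lesssim N^{k-1+\ep}\qquad\text{and, for }N\ge2,\qquad|\pa^kh_N|\le c\,\tau^{-\ell}N^{k-1+d/2-b},$$
with $c$ independent of $\tau$ and $N$. We use the first bound for $N\le\tau^{-1-1/(2d+4)}$ and the second for larger $N$. This gives
$$\tau^k|\pa^kh|\le c'\big(\tau^{1/2-\ep}+\tau^{\beta}\big),\qquad \beta=\frac{b+1-k-d/2}{2d+4}-1-\frac d2>0 .$$
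So, after rescaling by $\tau$, the data on $D$ converge in $C^{d+2}\times C^{d+1}$ to those of the constant metric $\eta+h(0)$ as $\tau\to0$. Fix $\tau$ so small that (F2) applies, and work in the rescaled picture.

Let $\iota$ be the embedding of $R$ into the maximal development of the interior of $D$. A past-directed causal curve that starts in $\iota(R)$ stays in $\iota(R)$ until it meets the initial slice, and so it meets that slice at $|\bar z|<\frac{11}{10}$. On the other hand, from a point $z\in M_0$ there is a past-directed causal segment in $M_0$ that meets the slice at radius $|\bar z|+\frac9{10}z^0$. Therefore $\iota(R)\cap M_0$ is contained in
$$\big\{z^0\ge0,\ |\bar z|+\tfrac9{10}z^0\le\tfrac{11}{10}\big\},$$
which is a compact subset of $M_0$. Thus $\iota(R)\cap M_0$ is non-empty, and both open and closed in the connected set $\iota(R)$. So all of $\iota(R)$ lies in this compact set, which proves ii).

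Finally, a causal curve that stays in a compact subset of a globally hyperbolic spacetime has an endpoint. \qed

\paragraph{Proof of Theorem \ref{thm:global}:} The metric extends continuously to $[0,T]\times\Sigma$, as a Lorentzian metric for which $dt$ is timelike. Causal curves parametrized by $t$ therefore have bounded speed. Thus $M$ is a future development of $\{0\}\times\Sigma$, and we regard it as a causally convex subset of the maximal development $M_{\max}$.

Let $\gamma$ be a future-inextendible causal curve of $M$. It converges to a point $q\in\{T\}\times\Sigma$. After multiplying $g$ by a constant, we can choose coordinates centred at $q$ in which $g(q)=\eta$, $x^0$ is a positive multiple of $t-T$, and $\cC\subset M$. Let $D$ and $R$ be given by Theorem \ref{thm:local}, with $D$ very close to $q$.

The disc $D$ is acausal. Indeed, a causal curve between two of its points covers a short interval of $t$, and so it stays near $q$. There the $C^1$ function $y^0$ has timelike gradient, and this function is constant on $D$.

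By (F3) and (F1), the maximal development of the interior of $D$ embeds into $M_{\max}$. On $R$ this embedding agrees with the inclusion, because both are isometries that fix the base of $R$ and preserve the time orientation. Hence the final part of $\gamma$ lies in a compact subset of $M_{\max}$, and $\gamma$ has an endpoint there. \qed

\section{Aside: some remarks on the hypotheses}\label{aside}

\paragraph{Null boundaries:} The cone in Theorem \ref{thm:local} cannot be replaced by the past of a null hypersurface. Consider, for small $u<0$, the plane wave
$$g=-2\,du\,dv+F(u)^2\big(e^{\phi(u)}dx^2+e^{-\phi(u)}dy^2\big),\qquad \phi=|u|^{3/2},\quad F''=-\tfrac14(\phi')^2F,\quad F(0)=1 .$$
It is vacuum and Lipschitz up to $u=0$, but its curvature in a parallel frame grows like $|u|^{-1/2}$. Singularities of this kind, like those of \cite{Ang,LR1,Luk}, are carried along null hypersurfaces from the data. Theorem \ref{thm:local} shows that, within the class $\pa g\in L^{p_0}$, they cannot be created at a first point.

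\paragraph{Comparison with \cite{KR,Wang}:} Those criteria assume a supremum bound in space, but only for the deformation tensor of the unit normal of a special foliation. Ours assumes only integrability and allows any coordinates, but it involves all the Christoffel symbols. Neither hypothesis formally implies the other.

\paragraph{The exponent:} All the losses $\mu^{C\ep}$ above come from crude estimates, and we have not tried to make $p_0$ small. Scaling singles out $p=d$ as the critical exponent. We do not know whether the criterion holds for every $p>d$.

\end{document}
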